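\documentclass[10pt]{article}
\usepackage[a4paper,total={5.7in,9.2in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\Hess}{\mathsf{Hess}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{On complete manifolds with pointwise pinched Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a scale-invariant Bonnet--Myers theorem in every dimension $n\ge3$.

Let $(M^n,g)$ be complete with non-negative Ricci curvature. If, at each point, the largest Ricci eigenvalue is at most $K$ times the smallest, where $K<\min\{n-1,\,9-\frac{8}{n-1}\}$, then $M$ is compact or Ricci-flat. In particular, pinching by the dimension-free constant $1/8$ suffices for all $n\ge10$.

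The same conclusion holds if $\Ric\ge\epsilon\R g$ with $0<1/\epsilon<\min\{2n-2,\,n+2+2\sqrt{n-1}\}$.

Nothing is assumed about the full curvature tensor or the volume of balls. For these constants, this answers a question of Hamilton and Ni, and it yields diameter bounds in terms of averages of the scalar curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

The Bonnet--Myers theorem deduces compactness from a hypothesis that fixes a length scale. Hamilton conjectured \cite[Conjecture 3.39]{CLN} that a complete non-flat $3$-manifold is compact under the scale-free hypothesis
\begin{equation}\label{pinch}
\Ric\ge\epsilon\R g\ge0\quad\text{for some }\epsilon>0,
\end{equation}
where $\R$ is the scalar curvature. After work of Chen and Zhu \cite{CZ}, this was proved in \cite{Lott,DSS,LT}. Ni asked whether \eqref{pinch} and $\R>0$ imply compactness in every dimension \cite[Remark 3.1]{Ni05}; see also \cite{Ni25}.

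In higher dimensions, the known answers mostly require further structure. They cover locally conformally flat manifolds \cite{MC,Cheng}, PIC1 pinched manifolds \cite{DLSST}, and classes of K\"ahler manifolds \cite{LN,Yin,DJ}. The closest result to ours is due to Deng and Ji \cite[Remark 3.1]{DJ}: a complete $4$-manifold satisfying \eqref{pinch} with $\epsilon>1/6$ is compact or Ricci-flat. Their argument estimates $\int\R^2$, which is scale invariant only in dimension four. For $n\ge5$, we know of no earlier result in which Ricci pinching alone, with any constant short of the Einstein value, forces compactness.

This paper provides such constants in all dimensions, and shows that the admissible ratio of the extreme eigenvalues can be taken independent of the dimension.

Our starting point is an idea of Cucinotta and Mondino \cite[Lemma 3.2]{CM}. They insert harmonic splitting maps into the Bochner formula to bound the integral of the lowest Ricci eigenvalues where the map is non-degenerate. They then show that the remaining set is small, and iterate on a covering of it. Curvature can concentrate on that set, so their estimates concern truncations, or powers below one. We show that pinching rules out concentration, and that their scheme then gives an $L^2$ bound at all scales, even under collapse.

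Throughout, $(M^n,g)$ is complete, connected and without boundary, $n\ge3$, and $D\in(0,+\infty]$ is its diameter. The extreme eigenvalues of $\Ric$ are $\lambda_{\min}$ and $\lambda_{\max}$.

\begin{thm}\label{T1}
Let $\epsilon>0$ and assume that
\begin{equation}\label{weak}
\Ric\ge\epsilon\R g\ge0,\qquad |\Ric|^2\le\Big(\frac{n}{4(n-1)}-\epsilon\Big)\R^2 .
\end{equation}
Then, for every $x\in M$ and every finite $r\in(0,D]$,
\[
r^2\Big(\fint_{B_r(x)}\R^2\Big)^{1/2}\le C(n,\epsilon).
\]
\end{thm}

This estimate is the tool behind the other results. To state the main one, set
\[
K_n:=\min\Big\{n-1,\ 9-\frac8{n-1}\Big\},\qquad
\epsilon_n:=\max\Big\{\frac1{2(n-1)},\ \frac1{n+2+2\sqrt{n-1}}\Big\},
\]
and consider the following conditions, each of which implies \eqref{weak} for some $\epsilon>0$ by Lemma \ref{Lcone}.
\begin{enumerate}[(i)]
\item\label{c1} $0\le\lambda_{\max}\le K\lambda_{\min}$ on $M$, for a constant $K\in[1,K_n)$.
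\item\label{c2} $\Ric\ge\epsilon\R g\ge0$ on $M$, for a constant $\epsilon\in(\epsilon_n,1/n]$.
\end{enumerate}

\begin{thm}\label{T2}
If $(M^n,g)$ satisfies \ref{c1} or \ref{c2}, then $M$ is compact or Ricci-flat.
\end{thm}

We have $K_n=n-1$ for $n\le9$, and $K_n>8$ for $n\ge10$. Moreover, $\epsilon_n=\frac1{2(n-1)}$ for $n\le10$, so the four-dimensional theorem of \cite{DJ} extends with the same formula up to dimension ten. Theorem \ref{T2} follows from a quantitative statement, which bounds the diameter in terms of the scalar curvature on a single ball.

\begin{thm}\label{T3}
Assume \ref{c1} or \ref{c2}. There are $C,\gamma>0$, depending only on $n$ and the pinching constant, such that for every $x\in M$ and every finite $r\in(0,D]$,
\[
r^2\fint_{B_r(x)}\R\le C\Big(\frac rD\Big)^{\gamma}.
\]
The right-hand side is read as zero if $D=+\infty$.
\end{thm}

The improvement over Theorem \ref{T1} comes from a second use of the Bochner formula. The harmonic function is replaced by a positive solution of $-\Delta v=\R v^{1+\theta}$, suitably localized, and the formula is combined with the contracted Bianchi identity. The vector field used for this is in the tradition of Obata \cite{Ob} and Gidas--Spruck \cite{GS}.

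In the non-collapsed case the weaker hypothesis \eqref{weak} is enough.

\begin{thm}\label{T4}
A non-compact manifold with Euclidean volume growth satisfying \eqref{weak} is Ricci-flat. In every dimension, this applies if $0\le\lambda_{\max}\le K\lambda_{\min}$ with $1\le K<n-1$.
\end{thm}

We do not decide Ni's question for arbitrary pinching constants, and we do not prove that $K_n$ and $\epsilon_n$ are optimal. Remark \ref{Rend} explains why $n-1$ and $\frac1{2(n-1)}$ are natural barriers.

Section \ref{S2} collects background material. Theorems \ref{T1} and \ref{T4} are proved in Section \ref{S3}. Section \ref{S4} contains the weighted Bochner inequality, from which Theorems \ref{T3} and \ref{T2} are derived in Section \ref{S5}.

\section{Preliminaries}\label{S2}

We set $k:=n-1$. The volume of a set $E$ is $|E|$, and $V(x,r):=|B_r(x)|$. If $B=B_r(x)$, then $tB:=B_{tr}(x)$. Unless indicated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and the pinching constant.

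When $\Ric\ge0$, we use the Bishop--Gromov inequality $V(x,s)\ge(s/r)^nV(x,r)$ for $s\le r$, and the following inequalities.

\begin{thm}[\cite{Bu,SC}]
Let $\Ric\ge0$ and $B=B_r(x)$. For Lipschitz $f$, with average $f_B$ on $B$,
\begin{equation}\label{poin}
\fint_B|f-f_B|\le C(n)\,r\fint_B|\nabla f|.
\end{equation}
If $r\le D/10$ and $f\in W^{1,2}_0(B)$, then
\begin{equation}\label{sob}
\Big(\fint_B|f|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}{2n}}\le C(n)\,r\Big(\fint_B|\nabla f|^2\Big)^{1/2}.
\end{equation}
\end{thm}

Inequality \eqref{sob} is the Sobolev--Poincar\'e inequality on $3B$, applied to the extension of $f$ by zero. This extension vanishes on a ball of radius $r$ contained in $3B$.

The next result, from \cite{CC} (see also \cite[Section 6]{CJN}), is needed only for Theorem \ref{T4}.

\begin{thm}\label{Tcone}
Let $M$ have $\Ric\ge0$ and Euclidean volume growth, and fix $x\in M$ and $\delta>0$. For all large $s$ there is a smooth function $u$ on $B_s(x)$ with $|u-\sd(x,\cdot)^2|\le\delta s^2$ and
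\[
\fint_{B_s(x)}\Big(|\Hess\,u-2g|^2+s^{-4}\big(|\nabla u|^2-4u\big)^2\Big)\le\delta^2 .
\]
\end{thm}

For symmetric $2$-tensors, let $\sigma(X,X'):=\tr X\,\tr X'-\langle X,X'\rangle$. Expanding $\sigma(X'-X,X'-X)$ gives
\begin{equation}\label{square}
2\sigma(X,X')-\sigma(X',X')=\sigma(X,X)+|X'-X|^2\qquad\text{if }\tr X=\tr X'.
\end{equation}
We work with the following multiples of the Schouten and Einstein tensors:
\[
P:=2k\,\Ric-\R g,\qquad S:=(\tr P)g-P=k(\R g-2\Ric).
\]
They satisfy $\dv S=0$, $\tr P=(n-2)\R$ and
\begin{equation}\label{sPP}
\sigma(P,P)=k\big(n\R^2-4k|\Ric|^2\big).
\end{equation}
If $\Ric\ge0$, then $|P|+|S|\le C\R$. For a smooth function $u$ with Hessian $H$, the Bianchi identity and the Bochner formula give, respectively,
\begin{align}
\dv(S\nabla u)&=\sigma(P,H),\label{bianchi}\\
\dv\big((\Delta u\,g-H)\nabla u\big)&=\sigma(H,H)-\Ric(\nabla u,\nabla u).\label{bochner}
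\end{align}

\begin{lemma}\label{Lcone}
Assume that $0\le\lambda_{\max}\le K\lambda_{\min}$ with $1\le K<k$, or that $\Ric\ge\epsilon'\R g\ge0$ with $\frac1{2k}<\epsilon'\le\frac1n$. Then \eqref{weak} holds for some $\epsilon>0$ depending only on $n$ and on $K$ or $\epsilon'$.
\end{lemma}

\begin{proof}
The second hypothesis implies the first with $K=(1-k\epsilon')/\epsilon'<k$. Under the first, $\Ric\ge\R g/(nK)$. Write $\lambda=\lambda_{\min}$. Summing $(\lambda_i-\lambda)(K\lambda-\lambda_i)\ge0$ over the eigenvalues gives
\begin{equation}\label{var}
|\Ric|^2\le\lambda\R+K\lambda(\R-n\lambda).
\end{equation}
Hence
\[
n\R^2-4k|\Ric|^2\ge n(\R-2k\lambda)^2+4k(k-K)\lambda(\R-n\lambda).
\]
The right-hand side is positive unless $\Ric=0$, and we conclude by homogeneity and compactness.
\end{proof}

\section{Integral estimates and a first application}\label{S3}

\subsection{Proof of Theorem \ref{T1}}

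The first lemma is a version of \cite[Lemma 3.2]{CM} with one splitting direction. It requires no symmetry of the ball, because the splitting functions are built at a smaller scale.

\begin{lemma}\label{Lgood}
Let $\Ric\ge0$, let $B=B_r(x)$ with $r\le D/20$, and let $\tau\in(0,1/4)$. There is a measurable set $E\subset B$ such that
\[
|B\setminus E|\le C(n)\tau|B|,\qquad r^2\int_E\lambda_{\min}\le C(n)\tau^{-2}|B|.
\]
\end{lemma}

\begin{proof}
Choose $z$ with $\sd(z,x)=4r$ and set $\varrho:=\sd(z,\cdot)$. By Laplacian comparison, $k/r-\Delta\varrho$ is a non-negative measure on $3B$. Integrating a cut-off function against it shows that the total variation of $\Delta\varrho$ satisfies
\begin{equation}\label{tv}
|\Delta\varrho|(2B)\le C|B|/r .
\end{equation}
Let $\{x_i\}$ be a maximal $\tau r$-separated subset of $B$, and let $B_i:=B_{\tau r}(x_i)$. These balls cover $B$, while the balls $2B_i\subset2B$ have overlap at most $C(n)$.

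Let $u_i$ be harmonic in $2B_i$, with $u_i-\varrho\in W^{1,2}_0(2B_i)$. The maximum principle gives $|u_i-\varrho|\le4\tau r$. Therefore
\begin{equation}\label{repl}
\int_{2B_i}|\nabla(u_i-\varrho)|^2=-\int_{2B_i}\langle\nabla\varrho,\nabla(u_i-\varrho)\rangle\le4\tau r\,|\Delta\varrho|(2B_i).
\end{equation}
Also $\int_{2B_i}|\nabla u_i|^2\le|2B_i|$, since $u_i$ minimizes energy.

Let $\eta$ be a cut-off function supported in $2B_i$, equal to $1$ on $B_i$, with $|\nabla\eta|\le2/(\tau r)$. Multiplying the Bochner formula by $\eta^2$ and integrating, we get
\[
\int\eta^2\big(|\Hess\,u_i|^2+\Ric(\nabla u_i,\nabla u_i)\big)\le2\int\eta|\nabla\eta||\nabla u_i||\Hess\,u_i|.
\]
It follows that $\int_{B_i}\Ric(\nabla u_i,\nabla u_i)\le4(\tau r)^{-2}|2B_i|$.

Set $E_i:=B_i\cap\{|\nabla u_i|\ge1/2\}$ and $E:=B\cap\bigcup_iE_i$. Summing the last estimate over $i$ gives the bound on $\int_E\lambda_{\min}$. Since $|\nabla\varrho|=1$ almost everywhere, we have $|\nabla(u_i-\varrho)|\ge1/2$ almost everywhere on $B_i\setminus E_i$. The bound on $|B\setminus E|$ now follows from \eqref{repl} and \eqref{tv}.
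\end{proof}

The next lemma prevents concentration on $B\setminus E$. It localizes the argument of De Lellis and Topping for the almost-Schur lemma \cite{DT}; compare also \cite{DJ}.

\begin{lemma}\label{Lrev}
Assume \eqref{weak}, let $B=B_r(x)$ with $r\le D/20$, and set $p:=\frac{2n}{n+2}$. Then
\[
\Big(\fint_B\R^2\Big)^{1/2}\le C\Big(\fint_{2B}\R^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
Let $u\in W^{1,2}_0(2B)$ solve $\Delta u=\tr P$, and set $Z:=\Hess\,u-P$. Subtract \eqref{bochner} from twice \eqref{bianchi}. By \eqref{square}, \eqref{sPP} and \eqref{weak},
\[
\dv\big((S+Z)\nabla u\big)=\sigma(P,P)+|Z|^2+\Ric(\nabla u,\nabla u)\ge c\,(\R^2+|Z|^2).
\]
Multiply by $\eta^2$, where $\eta$ is supported in $2B$, equals $1$ on $B$, and has $|\nabla\eta|\le2/r$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\int_B\R^2\le Cr^{-2}\int_{2B}|\nabla u|^2.
\]
The exponent conjugate to $p$ is $\frac{2n}{n-2}$. Hence \eqref{sob} yields
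\[
\fint_{2B}|\nabla u|^2=-(n-2)\fint_{2B}u\R\le Cr\Big(\fint_{2B}|\nabla u|^2\Big)^{1/2}\Big(\fint_{2B}\R^p\Big)^{1/p}.
\]
The two estimates imply the statement.
\end{proof}

From now on we write $a(x,r):=r^2\big(\fint_{B_r(x)}\R^2\big)^{1/2}$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $r\le D/40$, and let $E$ be given by Lemma \ref{Lgood} for the ball $B_{2r}(x)$. Note that $\R\le\lambda_{\min}/\epsilon$ and $\frac1p=\frac12+\frac1n$. We estimate the $L^p$ norm in Lemma \ref{Lrev} on $E$ by interpolation between $L^1$ and $L^2$, and on the complement of $E$ by H\"older's inequality. This gives
\[
a(x,r)\le C\tau^{-4/n}a(x,2r)^{1-2/n}+C\tau^{1/n}a(x,2r).
\]
Choosing $\tau$ small and using Young's inequality, we find for every $\kappa>0$ a constant $C_\kappa$ such that
\begin{equation}\label{absorb}
a(x,r)\le\kappa\,a(x,2r)+C_\kappa\qquad\text{for all }x\in M,\ r\le D/40.
\end{equation}

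We remove the first term by a standard covering argument (cf.\ \cite{Si}). Fix $x$ and $r\le D/40$, and set
\[
\Theta:=\sup\Big\{s^4\int_{B_s(y)}\R^2\ :\ \sd(x,y)+2s\le2r\Big\}<+\infty.
\]
Cover an admissible ball $B_s(y)$ by $C(n)$ balls $B_{s/4}(y')$ with $y'\in B_s(y)$. Each $B_{s/2}(y')$ is again admissible. Squaring \eqref{absorb} and multiplying by $V(y',s/4)$, we obtain
\[
(s/4)^4\int_{B_{s/4}(y')}\R^2\le2\kappa^2\Theta+2C_\kappa^2V(x,2r).
\]
Thus $\Theta\le C(n)\big(\kappa^2\Theta+C_\kappa^2V(x,2r)\big)$. For $\kappa=\kappa(n)$ small we get $\Theta\le CV(x,r)$, and hence $a(x,r)\le C$.

If $M$ is compact and $D/40<r\le D$, we cover $M$ by $C(n)$ balls of radius $D/40$ and use the Bishop--Gromov inequality.
\end{proof}

\subsection{The case of Euclidean volume growth}

\begin{proof}[Proof of Theorem \ref{T4}]
The last assertion follows from the first and Lemma \ref{Lcone}. Suppose that $\R\not\equiv0$, so that $\epsilon\le1/n$. Fix $x\in M$, a large number $L>3$, and a small $\delta>0$.

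By Theorem \ref{T1}, there are arbitrarily large radii $r$ with
\[
a(x,r)\ge\tfrac12\sup_{s\ge r}a(x,s)>0.
\]
Choose one so large that Theorem \ref{Tcone} applies with $s=4Lr$, and rescale so that $r=1$. Let $u$ be the resulting function on $B_{4L}(x)$. For $\delta$ small we have $|u-\sd(x,\cdot)^2|\le1$.

Put $A:=a(x,1)V(x,1)$. Lemma \ref{Lrev}, interpolation, and the choice of $r$ give
\begin{equation}\label{twosided}
\int_{B_2(x)}\R\ge cA,\qquad \int_{B_{2L}(x)}\R\le CL^{n-2}A .
\end{equation}
Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $t\in[3,L]$, set
\[
I(t):=\int_{B_{4L}(x)}\chi(u/t^2)\,\R.
\]
The integrand is supported in $B_{2L}(x)$. Since $\dv S=0$,
\[
0=\int\chi(u/t^2)\langle S,\Hess\,u\rangle+t^{-2}\chi'(u/t^2)\,S(\nabla u,\nabla u).
\]
We have $\tr S=k(n-2)\R$ and $S\le k(1-2\epsilon)\R g$. By the Cauchy--Schwarz inequality and $a(x,4L)\le2a(x,1)$, replacing $\Hess\,u$ by $2g$ and $|\nabla u|^2$ by $4u$ costs at most $C_L\delta A$. Therefore
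\[
tI'(t)\ge\beta I(t)-C_L\delta A,\qquad\beta:=\frac{n-2}{1-2\epsilon}>n-2.
\]
By \eqref{twosided}, $I(3)\ge cA$. If $\delta$ is small in terms of $L$, integration gives $I(L)\ge cL^\beta A$. For large $L$ this contradicts \eqref{twosided}.
\end{proof}

\section{A weighted Bochner inequality}\label{S4}

Under collapse there is no function with Hessian close to $2g$, and the preceding argument is unavailable. Its replacement is Proposition \ref{Pmain} below. We begin with the algebraic lemma that determines $K_n$ and $\epsilon_n$.

Let $m\in(0,1]$ and $t\ge0$. For a non-negative symmetric $n\times n$ matrix $T$ with trace $\rho$ and least eigenvalue $\lambda$, define
\[
\mathcal F_m(T,t):=k\big(n\rho^2-4k|T|^2\big)+t\Big[2k(2m+1)\lambda-\big(k-(k-3)m\big)\rho\Big]+c_mt^2,
\]
where
\[
c_m:=\frac m2-\frac{3(k-3)}{4k}m^2.
\]

\begin{lemma}\label{Lalg}
Fix a constant as in \ref{c1} or \ref{c2}. There are $m\in(0,1]$ and $c>0$ such that
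\[
\mathcal F_m(T,t)\ge c\,(\rho^2+t^2)
\]
for all $t\ge0$ and all $T$ satisfying the corresponding pinching condition.
\end{lemma}

\begin{proof}
The admissible pairs $(T,t)$ form a closed cone, on which $\mathcal F_m$ is continuous and homogeneous of degree two. It suffices to prove that $\mathcal F_m>0$ away from the origin.

\textbf{Condition \ref{c1}.} Let $\Phi$ be obtained from $\mathcal F_m$ by replacing $|T|^2$ with $\lambda\rho+K_n\lambda(\rho-n\lambda)$. By \eqref{var},
\[
\mathcal F_m\ge\Phi+4k^2(K_n-K)\lambda(\rho-n\lambda).
\]
The last term is non-negative, and it vanishes only if $\rho=n\lambda$, because $\lambda=0$ forces $T=0$. So it is enough to show that $\Phi\ge0$, and that $\Phi>0$ when $\rho=n\lambda$ and $(T,t)\ne0$.

If $k\le8$, then $K_n=k$ and we take $m=1$. With $y:=\rho-2k\lambda$,
\[
\Phi=kn\,y^2-3yt+\frac{9-k}{4k}\,t^2 .
\]
The discriminant is $k(k-8)\le0$, so $\Phi\ge0$. If $\rho=n\lambda$, then $y=-(k-1)\lambda\le0$, and $\Phi=0$ forces $\lambda=t=0$.

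If $k\ge9$, then $K_n=9-8/k$ and we take $m=\frac{k}{2(k-4)}$. Then $c_m=\frac{k(k-7)}{16(k-4)^2}$. With
\[
y:=\rho-(3k-1)\lambda,\qquad z:=\frac{t}{4(k-4)}-3(k-1)\lambda,
\]
expansion shows that
\[
\Phi=k\big[n\,y^2-2(k-5)yz+(k-7)z^2\big].
\]
This form in $(y,z)$ is positive definite, since $n(k-7)-(k-5)^2=4(k-8)>0$. If $\rho=n\lambda$, then $y=z=0$ forces $\lambda=t=0$.

\textbf{Condition \ref{c2}.} Here $\lambda\ge\epsilon\rho$ and $|T|^2\le\big(k\epsilon^2+(1-k\epsilon)^2\big)\rho^2$. Therefore
\begin{equation}\label{quad}
\mathcal F_m\ge b\rho^2+(b_1m-b_0)\rho t+c_mt^2,
\end{equation}
where
\[
b:=k(2k\epsilon-1)(3k-1-2kn\epsilon),\qquad b_0:=k(1-2\epsilon),\qquad b_1:=k-3+4k\epsilon .
\]
Since $\frac1{2k}<\epsilon\le\frac1n$, we have $b>0$ and $0<b_0<b_1$. Put $e:=3(k-3)/k$, so that $4c_m=2m-em^2$.

If $k\le9$, take $m=b_0/b_1<1$. The mixed term in \eqref{quad} vanishes, and $c_m>0$ because $e\le2$.

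If $k\ge10$, take
\[
m=\frac{b_0b_1+b}{b_1^2+eb}\in(0,1).
\]
The discriminant of the form in \eqref{quad} is
\[
(b_1m-b_0)^2-4bc_m=-\frac{b\,(2b_0b_1+b-eb_0^2)}{b_1^2+eb},
\]
and a direct computation gives
\[
2b_0b_1+b-eb_0^2=4k\Big[\big(1+(k-3)\epsilon\big)^2-k(1-n\epsilon)^2\Big].
\]
Since $k-3+n\sqrt k=(\sqrt k-1)(n+2+2\sqrt k)$, the bracket is positive precisely when $\epsilon>1/(n+2+2\sqrt k)$. The form is therefore positive definite.
\end{proof}

We fix $m$ as in Lemma \ref{Lalg} and set
\begin{equation}\label{alpha}
\alpha:=\frac{2k}{k+(k+3)m}\ \ge\ \frac{2k}{2k+3}\ >\ \frac{n-4}{n-2}.
\end{equation}

\begin{lemma}\label{Lid}
Let $\Lambda\ge0$ and $v>0$ be smooth on an open set, with $-\Delta v=\Lambda(\tr P)v$. Put $\psi:=-\log v$, $\xi:=\nabla\psi$, $w:=|\xi|$, $H:=\Hess\,\psi$, and
\begin{align*}
N&:=\frac{3m\alpha}{2k}\,w^2g+\frac{(1-2m)\alpha}{2}\,d\psi\otimes d\psi,\qquad Z:=H-\Lambda P-N,\\
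Y&:=v^\alpha\Big[2\Lambda S\xi-(\Delta\psi\,g-H)\xi+m\alpha w^2\xi\Big].
\end{align*}
If $\Ric\ge0$, then
\begin{equation}\label{ident}
v^{-\alpha}\dv Y\ge|Z|^2+\mathcal F_m(\Lambda\Ric,\alpha w^2)+2S(\xi,\nabla\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta\psi=\Lambda\tr P+w^2$, and \eqref{alpha} gives $\tr N=w^2$. Hence $\tr H=\tr(\Lambda P+N)$. For every symmetric tensor $X$,
\begin{equation}\label{sN}
2\sigma(N,X)=\alpha\big[(1+m)w^2\tr X+(2m-1)X(\xi,\xi)\big].
\end{equation}
Taking $X=N$ gives $\sigma(N,N)=(c_m+m)\alpha^2w^4$.

Use $\nabla v^\alpha=-\alpha v^\alpha\xi$, together with \eqref{bianchi} and \eqref{bochner}. The three terms of $Y$ contribute to $v^{-\alpha}\dv Y$, respectively,
\begin{align*}
&2\Lambda\sigma(P,H)-2\alpha\Lambda S(\xi,\xi)+2S(\xi,\nabla\Lambda),\\
&-\sigma(H,H)+\Ric(\xi,\xi)+\alpha\big(w^2\Delta\psi-H(\xi,\xi)\big),\\
&m\alpha\big(w^2\Delta\psi+2H(\xi,\xi)\big)-m\alpha^2w^4 .
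\end{align*}
By \eqref{sN} and \eqref{square}, the terms containing $H$ or $\Delta\psi$ add up to
\[
2\sigma(\Lambda P+N,H)-\sigma(H,H)=\sigma(\Lambda P+N,\Lambda P+N)+|Z|^2.
\]
Expanding the right-hand side and applying \eqref{sN} with $X=P$, we find
\begin{align*}
v^{-\alpha}\dv Y={}&|Z|^2+\Ric(\xi,\xi)+2S(\xi,\nabla\Lambda)+\Lambda^2\sigma(P,P)\\
&+\alpha\Lambda\big[(2m+1)P(\xi,\xi)-(1-m)w^2\tr P\big]+c_m\alpha^2w^4 .
\end{align*}
The bracket equals $2k(2m+1)\Ric(\xi,\xi)-\big(k-(k-3)m\big)\R w^2$. Now \eqref{ident} follows from \eqref{sPP} and $\Ric(\xi,\xi)\ge\lambda_{\min}w^2\ge0$.
\end{proof}

\begin{proposition}\label{Pmain}
Assume \ref{c1} or \ref{c2}. There is $\theta_0>0$, depending only on $n$ and the pinching constant, with the following property. Let $\theta\in(0,\theta_0]$, let $j,\ell\ge1$ be integers, let $\Omega\subset M$ be open, and let $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$. If $v>0$ is smooth and solves $-\Delta v=\eta^\ell\R v^{1+\theta}$ in $\Omega$, then
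\[
\int\eta^{4j}\big|\nabla v^{\alpha/4}\big|^4\le C_{j,\ell}\int\eta^{4j-4}|\nabla\eta|^4v^\alpha .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{Lid} with $\Lambda=\eta^\ell v^\theta/(n-2)$, and put $G:=|Z|^2+\Lambda^2\R^2+w^4$. Then $|Y|\le Cv^\alpha G^{3/4}$.

Since $\eta\nabla\Lambda=-\theta\eta\Lambda\xi+\ell\Lambda\nabla\eta$ and $|S|\le C\R$, we have
\[
\eta\,|S(\xi,\nabla\Lambda)|\le C\theta\eta\,G+C\ell|\nabla\eta|\,G^{3/4}.
\]
By Lemma \ref{Lalg}, the first two terms on the right of \eqref{ident} add up to at least $cG$. So, for $\theta_0$ small independently of $j$ and $\ell$,
\[
\eta\,\dv Y\ge v^\alpha\big(c\,\eta\,G-C\ell|\nabla\eta|\,G^{3/4}\big).
\]
Multiplying by $\eta^{4j-1}$ and integrating by parts yields
\[
\int\eta^{4j}v^\alpha G\le C_{j,\ell}\int\eta^{4j-1}|\nabla\eta|\,v^\alpha G^{3/4}.
\]
We conclude by H\"older's inequality, since $|\nabla v^{\alpha/4}|^4=(\alpha/4)^4v^\alpha w^4\le Cv^\alpha G$.
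\end{proof}

\section{Large scale geometry under Ricci pinching}\label{S5}

\subsection{A trace inequality for the scalar curvature}

Theorem \ref{T1} enters the argument through the next lemma, a subcritical form of Adams' trace inequality \cite{Ad}. We prove it in order to show that no lower volume bound is involved.

\begin{lemma}\label{Ltrace}
Assume \eqref{weak} and $D\ge20$, and let $\Omega:=B_2(x)$. If $q\ge4$ and $(n-4)q<4(n-2)$, then every $h\in C_c^\infty(B_1(x))$ satisfies
\[
\Big(\fint_\Omega(1+\R)|h|^q\Big)^{1/q}\le C_q\Big(\fint_\Omega|\nabla h|^4\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Normalize $\fint_\Omega|\nabla h|^4=1$. Let $\mu$ be the measure with density $1+\R$, restricted to $B_1(x)$. By Theorem \ref{T1}, $\mu(B_s(z))\le Cs^{-2}V(z,s)$ for all $z$ and all $s\le1$.

For $y\in B_1(x)$ and $s\le1$, put $G_s(y):=\fint_{B_s(y)}|\nabla h|^4$. The Bishop--Gromov inequality gives $G_s\le Cs^{-n}$. Together with Fubini's theorem, it also gives
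\[
\int G_s\,d\mu\le C\int|\nabla h|^4(z)\,\frac{\mu(B_s(z))}{V(z,s)}\,dz\le Cs^{-2}|\Omega| .
\]
Consequently,
\[
\Big(\frac1{|\Omega|}\int G_s^{q/4}\,d\mu\Big)^{1/q}\le Cs^{-\nu},\qquad\nu:=\frac{n(q-4)+8}{4q}<1.
\]
By \eqref{sob}, the average of $|h|$ on $B_1(y)$ is at most $C$. Telescoping \eqref{poin} over the balls $B_{2^{-i}}(y)$ then gives
\[
|h(y)|\le C+C\sum_{i\ge0}2^{-i}G_{2^{-i}}(y)^{1/4}.
\]
Since $\nu<1$, the statement follows from Minkowski's inequality.
\end{proof}

We combine this with Proposition \ref{Pmain}. By \eqref{alpha}, we can fix $\theta>0$ such that
\[
\theta\le\min\{\theta_0,1\},\qquad\theta<\frac4{n-2},\qquad(n-4)(1+\theta)<(n-2)\alpha .
\]
We then fix, in this order:
\begin{itemize}
\item a number $q>4$ with $q\ge4(1+\theta)/\alpha$ and $(n-4)q<4(n-2)$;
\item an integer $j\ge2$ with $4/q+\alpha/j\le1$;
\item an integer $\ell\ge4j(1+\theta)/\alpha$.
\end{itemize}
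All these depend only on $n$ and the pinching constant.

\begin{proposition}\label{Psob}
Assume \ref{c1} or \ref{c2}, and let $D\ge20$ and $\Omega:=B_2(x)$. Every $f\in W^{1,2}_0(\Omega)$ satisfies
\[
\frac1{|\Omega|}\int_{B_{1/2}(x)}\R|f|^{2+\theta}\le C\Big(\fint_\Omega|\nabla f|^2\Big)^{1+\theta/2}.
\]
\end{proposition}

\begin{proof}
Choose $\eta\in C_c^\infty(B_1(x))$ with $0\le\eta\le1$, $\eta=1$ on $B_{1/2}(x)$, and $|\nabla\eta|\le4$. It suffices to bound
\[
\mathcal S:=\sup\Big\{\fint_\Omega\eta^\ell\R|f|^{2+\theta}\ :\ f\in W^{1,2}_0(\Omega),\ \fint_\Omega|\nabla f|^2\le1\Big\},
\]
and we may assume $\mathcal S>0$.

\textbf{Step 1: an extremal function.} Since $2+\theta<\frac{2n}{n-2}$, Rellich's theorem provides a maximizer $f\ge0$. Its Euler--Lagrange equation is $-\Delta f=\mathcal S^{-1}\eta^\ell\R f^{1+\theta}$. Hence $v:=\mathcal S^{-1/\theta}f$ solves
\[
-\Delta v=\eta^\ell\R v^{1+\theta}\quad\text{in }\Omega .
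\]
By elliptic regularity for subcritical equations and the strong maximum principle, $v$ is smooth and positive in $\Omega$. Set
\[
\bar v:=\fint_\Omega v,\qquad\mathfrak m:=\fint_\Omega\eta^\ell\R v^{1+\theta}.
\]
By \eqref{sob},
\begin{equation}\label{upper}
0<\bar v\le C\mathcal S^{-1/\theta}.
\end{equation}

\textbf{Step 2: $\bar v\le C\mathfrak m$.} Testing the equation with $\min\{v,s\}$, for $s>0$, gives $\fint_\Omega|\nabla\min\{v,s\}|^2\le s\,\mathfrak m$. Then \eqref{sob} implies
\[
\frac{|\{v>s\}|}{|\Omega|}\le\Big(\frac{C\mathfrak m}{s}\Big)^{\frac n{n-2}}.
\]
The left-hand side is also at most $1$, and integration in $s$ proves the claim.

\textbf{Step 3: $\mathfrak m\le C\bar v^{1+\theta}$.} Let $h:=\eta^jv^{\alpha/4}$ and $X:=(\fint_\Omega|\nabla h|^4)^{1/4}<+\infty$. Proposition \ref{Pmain} gives
\[
X^4\le C\fint_\Omega\eta^{4j-4}v^\alpha=C\fint_\Omega h^{4-4/j}\,v^{\alpha/j}.
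\]
By the choice of $j$, H\"older's inequality and Lemma \ref{Ltrace} bound the right-hand side by $CX^{4-4/j}\,\bar v^{\alpha/j}$. Thus $X^4\le C\bar v^\alpha$.

By the choice of $\ell$, we have $\eta^\ell v^{1+\theta}\le h^{4(1+\theta)/\alpha}$, and this exponent is at most $q$. Theorem \ref{T1} gives $\fint_\Omega\R\le C$. Another application of H\"older's inequality and Lemma \ref{Ltrace} therefore yields
\[
\mathfrak m\le C\Big(\fint_\Omega\R h^q\Big)^{\frac{4(1+\theta)}{\alpha q}}\le CX^{4(1+\theta)/\alpha}\le C\bar v^{1+\theta}.
\]

Steps 2 and 3 show that $\bar v\ge c$. By \eqref{upper}, $\mathcal S\le C$.
\end{proof}

\subsection{Diameter bounds and compactness}

\begin{proof}[Proof of Theorems \ref{T3} and \ref{T2}]
Let $L\le D/20$ be finite and let $r\le L/2$. We claim that
\begin{equation}\label{decay}
r^2\fint_{B_r(x)}\R\le C\,(r/L)^{\theta/2}.
\end{equation}
By scaling, we may take $L=1$. Put $\omega:=V(x,r)/V(x,1)$.

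Apply Proposition \ref{Psob} to a function equal to $1$ on $B_r(x)$, supported in $B_{2r}(x)$, with gradient at most $2/r$. This gives
\[
r^2\fint_{B_r(x)}\R\le C\big(\omega/r^2\big)^{\theta/2}.
\]
On the other hand, the Cauchy--Schwarz inequality and Theorem \ref{T1} on $B_1(x)$ give
\[
r^2\fint_{B_r(x)}\R\le C\,r^2\omega^{-1/2}.
\]
If $\omega\le r^3$, the first bound is at most $Cr^{\theta/2}$. If $\omega>r^3$, the second is at most $Cr^{1/2}\le Cr^{\theta/2}$. This proves \eqref{decay}.

If $M$ is non-compact, we let $L\to+\infty$ in \eqref{decay} and obtain $\R\equiv0$. Since $\Ric\ge0$, the manifold is Ricci-flat.

If $M$ is compact, we take $L=D/20$ in \eqref{decay} when $r\le D/40$, and use Theorem \ref{T1} for the remaining radii. Both theorems follow, with $\gamma=\theta/2$.
\end{proof}

\begin{remark}\label{Rend}
On $[1,+\infty)\times\mathbb T^{k}$, with $\mathbb T^k$ a flat torus, consider the metric $dt^2+\phi^{2/k}g_{\mathbb T^k}$, where $\phi=1-e^{-t}$. Its Ricci eigenvalues are
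\[
\frac{e^{-t}}{k\phi}\quad\text{(with multiplicity $k$)},\qquad\frac{e^{-t}}{\phi}+\frac{k-1}{k}\,\frac{e^{-2t}}{\phi^2}.
\]
They are positive, and as $t\to+\infty$,
\[
\frac{\lambda_{\max}}{\lambda_{\min}}\to n-1,\qquad\frac{\lambda_{\min}}{\R}\to\frac1{2(n-1)}.
\]
Thus every $K>n-1$ and every $\epsilon<\frac1{2(n-1)}$ occurs on a complete end of positive Ricci curvature. Improving $K_n$ for $n\le9$, or $\epsilon_n$ for $n\le10$, would require showing that such ends have no filling with the same pinching.
\end{remark}

\end{document}
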